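# Discretized Sums of Independent Random Vectors and the Stochastic Knapsack Problem

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a polynomial-time approximation scheme for the stochastic knapsack problem with arbitrary independent item sizes that does not enlarge the knapsack. Given an allowed overflow probability $p$, it finds a set that has a $1-\epsilon$ fraction of the optimal profit and overflows the original capacity with probability at most $p+\epsilon$. Earlier schemes either increased the capacity or restricted the distributions. Ours also handles any fixed number of resources.

The scheme rests on a probabilistic theorem. Up to translation and an error $\epsilon$ in Kolmogorov distance, a sum of independent random vectors is determined by $\mathrm{poly}(1/\epsilon)$ of its summands and $\mathrm{poly}(1/\epsilon)$ additive statistics of the others. These bounds depend neither on the number of summands nor on their supports.

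We also show that the slack in $p$ is necessary: without it, the best ratio achievable for any fixed $p$ is $1/2$, unless P = NP. Under the Exponential Time Hypothesis, the exponent of the running time must be polynomial in $1/\epsilon$.

## 1 Introduction

Kleinberg, Rabani and Tardos [17] introduced the *stochastic knapsack problem* to model the admission of bursty connections to a link. Items have profits and independent random sizes, and we seek the most profitable set whose total size exceeds the capacity with probability at most $p$. For on-off sizes they gave an $O(\log(1/p))$-approximation. Approximation schemes followed for Poisson, exponential and on-off sizes [14], for Gaussian sizes [16], and then for arbitrary sizes [2, 20].

The schemes for arbitrary sizes relax the overflow probability, and they also enlarge the knapsack by a factor $1+\epsilon$. De [7] removed the enlargement for three classes of sizes: $0/1$ variables, variables with a common support of constant size, and variables of bounded kurtosis. These classes do not include on-off sizes with different peaks, the original model of [17]. To our knowledge, the following question has remained open: ***Is there an approximation scheme for arbitrary size distributions that respects the capacity?***

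The enlargement can change the problem considerably. Suppose each item has size just above half the capacity with a small probability, and size zero otherwise. The true knapsack overflows when two items are active, and the enlarged one only when three are. A set that overflows the enlarged knapsack with a small probability $p$ then overflows the true one with probability of order $p^{2/3}$.

We answer the question affirmatively (Theorem 2.2), also for a joint chance constraint on any fixed number of resources. We then determine what happens when the overflow probability is not relaxed either (Theorem 4.1). For every fixed $p$, a $\frac12-\epsilon$ fraction of the optimum can be found in polynomial time, and a $\frac12+\epsilon$ fraction is NP-hard. If $p$ is part of the input, the problem is as hard to approximate as independent set.

The method also gives a PTAS, with no relaxation at all, for the best non-adaptive policy in the knapsack model of Dean, Goemans and Vondrák [8]. It gives an additive scheme for the path most likely to meet a deadline, without extending the deadline. None of these algorithms is practical, since a polynomial in $1/\epsilon$, or worse, appears in the exponent. Theorem 4.2 shows that a polynomial exponent is unavoidable.

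The basic idea comes from the work of Daskalakis and Papadimitriou on anonymous games [6]. They showed that the summands of a sum of independent random unit vectors can be discretized on a grid that does not depend on their number, while the law of the sum barely moves. An algorithm can then search over aggregate counts, of which there are polynomially many, instead of over profiles. We do the same with subsets of items.

The obstacle is that their theorem, and its sharper successors [5, 9], concern summands with a common finite support. Our items may take exponentially large, unrelated values. The schemes of [2, 20] create a common support by rounding sizes to multiples of a small fraction of the capacity, and this is where the capacity is lost. We instead fit the grid to the unknown optimal set, using its own scale of fluctuation and the quantiles of its own large deviations. The rounding error then appears only in the probability.

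Section 2 states the probabilistic theorem and derives the algorithm, and Section 3 proves the theorem. Section 4 contains the lower bounds and the result on policies, Section 5 treats paths, and Section 6 lists open problems.

### 1.1 Definitions and Notation

Fix a dimension $d\ge1$. Constants in $O(\cdot)$, and the degrees of polynomials, may depend on $d$.

Item $i\in[n]$ has a profit $v_i\ge0$ and a size $X_i$. The size is a random vector in $\mathbb Z_{\ge0}^d$, given by its atoms and their rational probabilities; rational sizes can be scaled to integers. The sizes are independent. An instance also has a capacity $C\in\mathbb Z^d_{\geq 0}$ and a number $p\in(0,1)$. We write $N$ for its length in binary.

For a set $S$ of items, $v(S)=\sum_{i\in S}v_i$ and $X_S=\sum_{i\in S}X_i$, and similarly for other quantities. If $S$ is a multiset, repeated items contribute independent copies. Vectors are compared coordinatewise, and $x\le_J y$ means that $x_k\le y_k$ for all $k\in J$. The *overflow probability* and the optimum are
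$$f(S)=1-\Pr[X_S\le C],\qquad \mathrm{OPT}=\max\{v(S): f(S)\le p\}.$$

The *Kolmogorov distance* is
$$d_K(Y,Y')=\sup_{t\in\mathbb R^d}\big|\Pr[Y\le t]-\Pr[Y'\le t]\big|.$$
It does not increase if we delete coordinates or add the same independent vector to both sides.

Consider a finitely supported measure on $\mathbb R$ of total mass $m$. Scan its atoms from left to right, and mark an atom whenever the mass seen since the last mark, including this atom, exceeds $\gamma$. We call the marked atoms *$\gamma$-cut points*. There are at most $m/\gamma$ of them, and each open interval into which they divide the line has mass at most $\gamma$.

## 2 The Main Result

Our probabilistic result is the following.

**Theorem 2.1.** *For every $\epsilon\in(0,1)$ there are an integer $D$ and a rational $\tau>0$, with $d\le D\le 1/(6\tau)$ and $1/\tau=\mathrm{poly}(1/\epsilon)$, for which the following holds.*

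*Given $X_1,\dots,X_n$, we can compute a list of* templates *in time $N^{\mathrm{poly}(1/\epsilon)}$. A template assigns to each item a* center *$a_i\in\mathbb Q_{\ge0}^d$ and a* signature *$s_i\in\mathbb Q^D$. An item is* light *if $\|s_i\|_\infty\le\tau^2$, and* heavy *otherwise. For every $S\subseteq[n]$, some template on the list has these two properties.*

1. *$\sum_{i\in S}\|s_i\|_\infty\le1/\tau$. In particular, $S$ has at most $\tau^{-3}$ heavy items.*
2. *Let $S=G\cup A$ be a partition in which $A$ consists of light items. Let $A'$ be any multiset of light items with $\|s(A')-s(A)\|_\infty\le\tau$, and let $S'$ consist of $G$ and $A'$. Then*
$$d_K\big(X_S-a(S),\ X_{S'}-a(S')\big)\le\epsilon .$$

Thus, after guessing a few items, we may exchange all the others for any items with about the same total signature. Only the center of the sum has to be tracked exactly. This gives our main algorithmic result.

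**Theorem 2.2.** *For every fixed $d$, a deterministic algorithm running in time $N^{\mathrm{poly}(1/\epsilon)}$ returns a set $S$ with $v(S)\ge(1-\epsilon)\mathrm{OPT}$ and $f(S)\le p+\epsilon$.*

The proof uses two lemmas. The first evaluates a given set, by a compression familiar from approximate counting [15].

**Lemma 2.3.** *Given $S$ and $\gamma>0$, we can compute in time $\mathrm{poly}(N,1/\gamma)$ an explicit distribution within Kolmogorov distance $\gamma$ of $X_S$.*

**Proof.** Add the items one at a time. After each addition, take the $\frac{\gamma}{nd}$-cut points of each marginal, together with its largest atom. Round each coordinate up to the next such point. This leaves at most $(nd/\gamma+1)^d$ atoms.

The rounding affects the event $\{\cdot\le t\}$ only when some coordinate lies in the open interval that contains $t_k$. It therefore costs at most $\gamma/n$, and later additions do not amplify this error. All numbers keep polynomial length. ∎

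We state the second lemma in a form that we reuse in Section 4. Suppose the items are partitioned into groups, and at most one item, alone in its group, is declared mandatory. A *selection* contains the mandatory item and at most one item from each group.

**Lemma 2.4.** *In time $N^{\mathrm{poly}(1/\epsilon)}$ we can compute a list of selections with the following property. For every selection $S$, the list contains some $S'$ with $v(S')\ge(1-\epsilon)v(S)$ and*
$$\Pr[X_{S'}\le_J C]\ \ge\ \Pr[X_S\le_J C]-\epsilon\qquad\text{for all }J\subseteq[d].$$

**Proof.** We obtain the error $(4d+1)\epsilon$ in the probabilities, which suffices after rescaling $\epsilon$. Let $h=\lceil2D/\epsilon\rceil$. All selections with at most $h$ items go on the list, so assume $|S|>h$. The algorithm tries every value of each guess below, and we follow the correct guesses.

*The guesses.* Guess the template that Theorem 2.1 provides for $S$. Guess the set $H$ of the $h$ most profitable items of $S$. Guess the set $G$ consisting of $H$, the heavy items of $S$, and the mandatory item. Let $A=S\setminus G$.

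Guess also a vector $s^*$, with coordinates that are multiples of $\tau/3$, such that $\|s(A)-s^*\|_\infty\le\tau/3$. By Property 1 there are $O(\tau^{-2})^D$ possibilities.

Call an item *eligible* if it is light, its group does not meet $G$, and its profit is at most the least profit in $H$. Let $\mathcal P$ be the polytope of nonnegative vectors $x$, indexed by the eligible items, whose sum over each group is at most 1 and which satisfy
$$\Big\|\sum_i x_is_i-s^*\Big\|_\infty\le\tau/3 .$$
It contains the indicator vector of $A$.

*Rounding a vertex.* We round as in [13]. Let $x$ be a vertex of $\mathcal P$, or of $\mathcal P$ cut by at most $d$ further inequalities. The number of positive entries of $x$ is at most $D+d$ plus the number of tight group constraints.

Every tight group has a positive entry. A group containing a fractional entry either has two positive entries or is not tight. Hence at most $D+d\le2D$ groups contain fractional entries, and these entries sum to at most $2D$.

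Let $A'=\{i:x_i=1\}$ and $S'=G\cup A'$. Discarding the fractional entries has three effects:

- the signature changes by at most $2D\tau^2\le\tau/3$;
- the profit falls by at most $2D\min_{i\in H}v_i\le\epsilon v(S)$;
- no coordinate of the total center increases.

In particular $\|s(A')-s(A)\|_\infty\le\tau$. Writing $Y=X_S-a(S)$, Property 2 gives
$$d_K\big(Y,\ X_{S'}-a(S')\big)\le\epsilon.\tag{1}$$

*Locating the threshold.* Put $t=C-a(S)$. We do not know $t$, but a coarse version of it is enough. Round any vertex of $\mathcal P$ and apply Lemma 2.3 to the result. By (1), this yields an explicit random vector $W$ with $d_K(Y,W)\le2\epsilon$.

For each $k$, guess the largest atom $\tilde t_k$ of $W_k$ that is at most $t_k$, with $\tilde t_k=-\infty$ if there is none. Since $W_k$ has no mass in $(\tilde t_k,t_k]$,
$$\Pr[\tilde t_k<Y_k\le t_k]\le4\epsilon.\tag{2}$$

*The linear program.* Maximize $\sum_iv_ix_i$ over $\mathcal P$ subject to
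$$a(G)+\sum_ix_ia_i\le C-\tilde t .$$
The indicator of $A$ is feasible, because $\tilde t\le t$. Round an optimal vertex and put the resulting selection $S'$ on the list. Then $v(S')\ge(1-\epsilon)v(S)$ and $a(S')\le C-\tilde t$. By (1) and (2),
$$\Pr[X_{S'}\le_JC]\ge\Pr[X_{S'}-a(S')\le_J\tilde t]\ge\Pr[Y\le_J\tilde t]-\epsilon\ge\Pr[Y\le_Jt]-(4d+1)\epsilon .$$
The last probability equals $\Pr[X_S\le_JC]$. There are $N^{\mathrm{poly}(1/\epsilon)}$ guesses in all. ∎

**Proof of Theorem 2.2.** Apply Lemma 2.4 with singleton groups and accuracy $\epsilon/3$. Estimate the overflow probability of each listed set to within $\epsilon/3$ by Lemma 2.3. Return the most profitable set whose estimate is at most $p+2\epsilon/3$. The set listed for an optimal solution passes this test, and every set that passes has overflow probability at most $p+\epsilon$. ∎

**Remark.** Theorem 2.1 implies that, up to translation, the $2^n$ subset sums have an $\epsilon$-cover of size $N^{\mathrm{poly}(1/\epsilon)}$ in Kolmogorov distance. No such cover exists in total variation, the metric of [6]. To see this, let $X_i$ be uniform on $\{0,4^i\}$ and let $i\in S\setminus S'$. The support of $X_S$ splits into pairs at distance $4^i$, and no two atoms of $X_{S'}$ are at that distance. So every translate of $X_{S'}$ misses at least half the mass of $X_S$.

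### 2.1 Discussion of Proof Techniques

Moving a sum slightly is harmless if the sum is unlikely to lie near any given point. We therefore measure each coordinate at the scale where the summands have a large, but bounded, total truncated variance. The truncated variance is large enough for Esseen's inequality [11] to let us smooth the threshold. It is bounded, so few summands are individually significant and few large deviations occur. If no such scale exists, we work directly on the integer lattice, where smoothing costs nothing. This choice plays the role of the critical index in [4, 7], but needs no moment assumption.

We then replace the light summands by a compound Poisson law. This step is classical. It underlies Kolmogorov's uniform limit theorems [18, 1], and Li and Yuan [20] combined it with additive signatures for sizes rounded to a fixed grid. We prove the version we need.

The remaining difficulty is that the large deviations can take any of the values in the input, and cannot be rounded to a fixed grid. However, a threshold sees their intensity measure only through its distribution function. So it is enough to match the mass between a bounded number of its quantiles, much as in linear grouping for bin packing [12]. The quantiles are atoms of the input and can be guessed.

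## 3 Proof of Theorem 2.1

Let $\eta\le1/6$ be the reciprocal of an integer, and a sufficiently small constant multiple of $\epsilon$. Set
$$K=\eta^{-2},\quad\delta=\eta^3,\quad r=d\eta^{-9},\quad D=(2r+1)^d+d^2+d+1,\quad\tau=\eta/D .$$
Then $d\le D\le1/(6\tau)$. We prove Property 2 with error $O(\eta)$.

### 3.1 Centering at a Given Scale

For a finitely supported integer random variable $\xi$ and $\Delta>0$, define
$$m(\xi,\Delta)=\min_{a\in\mathbb R}\ \mathbb E\min\{1,(\xi-a)^2/\Delta^2\},$$
and fix a minimizer $a(\xi,\Delta)$.

**Lemma 3.1.** *Let $a=a(\xi,\Delta)$.*

1. *$a=\mathbb E[\xi\mid|\xi-a|\le\Delta]$. Hence a minimizer can be computed in polynomial time, it is nonnegative if $\xi$ is, and it is an integer if $\Delta=1/4$.*
2. *$m(\xi,\Delta/2)\le4m(\xi,\Delta)$.*
3. *If $\xi'$ is an independent copy of $\xi$, then $\mathbb E\min\{1,(\xi-\xi')^2/\Delta^2\}\ge m(\xi,\Delta)$.*

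**Proof.** Let $I=[a-\Delta,a+\Delta]$. The minimum is less than 1, so $\Pr[\xi\in I]>0$. For every $a'$, the objective at $a'$ is at most
$$\Pr[\xi\notin I]+\mathbb E[(\xi-a')^2;\ \xi\in I]/\Delta^2,$$
with equality at $a'=a$. So $a$ minimizes this quadratic, and equals the conditional mean. To compute it, try the conditional means of all runs of consecutive atoms. When $\Delta=1/4$, the interval $I$ contains only one integer.

Part 2 follows from $\min\{1,4z^2\}\le4\min\{1,z^2\}$. Part 3 follows by conditioning on $\xi'$. ∎

### 3.2 Choosing the Scales

Given scales $\Delta_1,\dots,\Delta_d\in\{\frac14,\frac12,1,2,\dots\}$, define for every item
$$a_{i,k}=a(X_{i,k},\Delta_k),\qquad Z_{i,k}=(X_{i,k}-a_{i,k})/\Delta_k .$$
For $z\in\mathbb R^d$, let $w(z)=\sum_k\min\{1,z_k^2\}$. Let $T(z)$ be $z$ with every coordinate of absolute value above 1 replaced by zero. The *weight* of item $i$ is $\mu_i=\mathbb E\,w(Z_i)$. By Lemma 3.1(1),
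$$\mathbb E\,T(Z_i)=0.\tag{3}$$

For the set $S$, we take $\Delta_k$ to be the least scale at which $\sum_{i\in S}m(X_{i,k},\Delta_k)\le K$. This inequality holds once $\Delta_k$ exceeds $n$ times the largest size, so there are $O(N)$ candidates for each scale. With this choice,
$$\mu(S)\le dK.\tag{4}$$

**Lemma 3.2.** *Every coordinate $k$ is of one of two kinds.*

- Lattice: *$Z_{i,k}$ is a multiple of 4 for every $i\in[n]$.*
- Spread: *$Z_{S,k}$ lies in any given interval of length 2 with probability $O(\eta)$.*

**Proof.** If $\Delta_k=1/4$, all centers in coordinate $k$ are integers, and the coordinate is of the first kind. Otherwise, minimality and Lemma 3.1(2) give $\sum_{i\in S}m(X_{i,k},\Delta_k)>K/4$.

Esseen's inequality [11] states that, for independent real $\xi_i$ with independent copies $\xi_i'$ and an absolute constant $c$,
$$\sup_x\Pr\Big[x\le\sum_i\xi_i\le x+1\Big]\le c\Big(\sum_i\mathbb E\min\{1,(\xi_i-\xi_i')^2\}\Big)^{-1/2}.$$
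Apply it to the variables $Z_{i,k}$, $i\in S$. By Lemma 3.1(3), the right side is at most $2c/\sqrt K=2c\eta$. ∎

### 3.3 The Discretization

Call an outcome $z$ a *jump* if $\|z\|_\infty>\delta$. Let $\nu_i$ be the law of $Z_i$ restricted to jumps, and let
$$b_i=\mathbb E[Z_i;\ \|Z_i\|_\infty\le\delta],\qquad\Gamma_i=\mathbb E[Z_iZ_i^{\top};\ \|Z_i\|_\infty\le\delta].$$

A template consists of the $d$ scales and, for each $k$, at most $r$ points chosen among the atoms of $Z_{1,k},\dots,Z_{n,k}$. There are $N^{O(dr)}$ templates. The chosen points divide each axis into singletons and open intervals. The products of these pieces form at most $(2r+1)^d$ *cells*.

The center of item $i$ is the vector $a_i$ defined above. Its signature $s_i$ lists $\mu_i$, the entries of $b_i$ and $\Gamma_i$, and the $\nu_i$-mass of each cell. We pad it with zeros to length $D$.

Every jump has $w(z)\ge\delta^2$, so $\nu_i$ has mass at most $\mu_i/\delta^2$. By (3), $b_i=-\int T\,d\nu_i$, so its entries obey the same bound. The entries of $\Gamma_i$ are at most $\mu_i$ in absolute value. Thus $\|s_i\|_\infty\le\mu_i/\delta^2$, and (4) gives
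$$\sum_{i\in S}\|s_i\|_\infty\le d\eta^{-8}\le1/\tau .$$
This is Property 1.

For the set $S$, we choose on axis $k$ the $\eta$-cut points of the $k$-th marginal of $\nu_S=\sum_{i\in S}\nu_i$. This measure has mass at most $d\eta^{-8}$, so there are at most $r$ such points. Every open slab between consecutive cut points, including the unbounded slabs, has $\nu_S$-mass at most $\eta$.

Now fix $G$, $A$ and $A'$ as in Property 2. Since $D\tau=\eta$, we have
$$\|s(A)-s(A')\|_1\le\eta,\qquad\mu(A),\ \mu(A')\le dK+1.\tag{5}$$
Also, every light item has $\mu_i\le\tau^2$.

### 3.4 The Compound Poisson Approximation

For a function $\psi$ on $\mathbb R^d$, let $\|\psi\|_j$ be the largest supremum norm among $\psi$ and its partial derivatives of order at most $j$.

Fix a nonincreasing $C^4$ function $\phi:\mathbb R\to[0,1]$ that equals 1 on $(-\infty,0]$ and 0 on $[1,\infty)$. Our smoothed threshold is $\Phi(y)=\prod_k\phi(y_k)$, and $\|\Phi\|_4=O(1)$.

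Define operators on bounded functions by
$$P_i\psi(y)=\mathbb E\,\psi(y+Z_i),\qquad L_i=P_i-I .$$
For a multiset $B$, let $P_B=\prod_{i\in B}P_i$ and $L_B=\sum_{i\in B}L_i$. These bounded operators commute with one another and with differentiation. For $u\ge0$, the operator $e^{uL_i}=e^{-u}\sum_ju^jP_i^j/j!$ averages over a compound Poisson shift. So, like $P_i$, it does not increase $\|\cdot\|_0$.

**Lemma 3.3.** *For $B=A$ and for $B=A'$, we have $\|P_B\Phi-e^{L_B}\Phi\|_0=O(\eta)$.*

**Proof.** By (3),
$$L_i\psi(y)=\mathbb E\big[\psi(y+Z_i)-\psi(y)-T(Z_i)\cdot\nabla\psi(y)\big].$$
If $\|Z_i\|_\infty\le1$, Taylor's theorem bounds the integrand by $\frac d2\|\psi\|_2\,w(Z_i)$. Otherwise $w(Z_i)\ge1$, and the integrand is at most $(d+2)\|\psi\|_1$ in absolute value.

Hence $\|L_i\psi\|_0=O(\mu_i)\|\psi\|_2$. Applying this bound to $L_i\Phi$, and to the derivatives of $\Phi$, gives $\|L_i^2\Phi\|_0=O(\mu_i^2)$. Since
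$$e^{L_i}-P_i=\int_0^1(1-u)\,e^{uL_i}L_i^2\,du,$$
we get $\|(e^{L_i}-P_i)\Phi\|_0=O(\mu_i^2)$.

Replace the factors of $P_B$ one at a time. The other factors commute with the one being replaced and are contractions. By (5), the total error is
$$O\Big(\sum_{i\in B}\mu_i^2\Big)=O(\tau^2K)=O(\eta).\qquad∎$$

### 3.5 Comparing the Two Laws

**Lemma 3.4.** *$\|e^{L_A}\Phi-e^{L_{A'}}\Phi\|_0=O(\eta)$.*

**Proof.** We have
$$e^{L_A}-e^{L_{A'}}=\int_0^1e^{uL_A+(1-u)L_{A'}}(L_A-L_{A'})\,du,$$
so it suffices to bound $\|(L_A-L_{A'})\Phi\|_0$.

On outcomes that are not jumps, expand $\Phi$ to second order. The remainder is $O(\|z\|_\infty^3)=O(\delta w(z))$. For $B=A$ and $B=A'$ this gives
$$L_B\Phi(y)=\int\big(\Phi(y+z)-\Phi(y)\big)\,d\nu_B(z)+b(B)\cdot\nabla\Phi(y)+\tfrac12\big\langle\Gamma(B),\nabla^2\Phi(y)\big\rangle+O(\delta\mu(B)).$$
The last term is $O(\delta K)=O(\eta)$. By (5), the terms involving $b$, $\Gamma$ and the total mass of $\nu$ differ between $A$ and $A'$ by $O(\eta)$. It remains to compare the integrals of $\Phi(y+z)$.

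Let $U$ have independent coordinates with density $-\phi'$. Then $\Phi(y+z)=\Pr[z\le U-y]$, so this function of $z$ is an average of indicators of orthants $Q=\{z\le t\}$.

Fix such an orthant. Let $R$ be the union, over $k$, of the open slab in direction $k$ that contains $t_k$, if there is one. Both $R$ and $Q\setminus R$ are unions of cells. Since $A\subseteq S$, we have $\nu_A(R)\le d\eta$, and so $\nu_{A'}(R)\le(d+1)\eta$ by (5). Applying (5) to $Q\setminus R$ as well,
$$|\nu_A(Q)-\nu_{A'}(Q)|\le(d+2)\eta .$$
Averaging over $U$ completes the proof. ∎

### 3.6 Removing the Smoothing

Lemmas 3.3 and 3.4 give $\|P_A\Phi-P_{A'}\Phi\|_0=O(\eta)$. Applying the contraction $P_G$, we obtain
$$|\mathbb E\,\Phi(Z_S-t)-\mathbb E\,\Phi(Z_{S'}-t)|=O(\eta)\qquad\text{for all }t\in\mathbb R^d.\tag{6}$$

To compare $\Pr[Z_S\le t]$ with $\Pr[Z_{S'}\le t]$, we may round $t_k$ down to a multiple of 4 in each lattice coordinate. In those coordinates, $\phi(y_k-t_k)$ then equals the indicator of $y_k\le t_k$ on the supports of both sums.

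Let $\mathbf e$ be the indicator vector of the remaining coordinates, which are spread. On both supports,
$$\Phi(y-t+\mathbf e)\le\mathbf 1[y\le t]\le\Phi(y-t).$$
By (6), both probabilities lie within $O(\eta)$ of the interval
$$\big[\mathbb E\,\Phi(Z_S-t+\mathbf e),\ \mathbb E\,\Phi(Z_S-t)\big].$$
The two functions differ only if $|y_k-t_k|<1$ in some spread coordinate. By Lemma 3.2, the interval therefore has length $O(\eta)$.

Hence $d_K(Z_S,Z_{S'})=O(\eta)$. Multiplying coordinate $k$ by $\Delta_k$ does not change this distance, and Property 2 follows. ∎

## 4 Extensions

Theorem 2.2 has two apparent weaknesses: it relaxes $p$, and its exponent depends on $\epsilon$. Neither can be removed. The proofs for this section are in the appendix.

**Theorem 4.1.** *Consider algorithms that must return a set with $f(S)\le p$, and fix $\epsilon>0$.*

*(a) For every fixed $d$ and $p\in(0,1)$, profit $(\frac12-\epsilon)\mathrm{OPT}$ can be obtained in polynomial time.*

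*(b) For $d=1$ and every fixed rational $p\in(0,1)$, obtaining profit $(\frac12+\epsilon)\mathrm{OPT}$ is NP-hard.*

*(c) For $d=1$ and $p$ part of the input, obtaining profit $\mathrm{OPT}/n^{1-\epsilon}$ is NP-hard. So is approximating within $n^{1-\epsilon}$ the least number of bins, each with overflow probability at most $p$, that hold all the items.*

The last problem is the stochastic bin packing problem of [17].

**Theorem 4.2.** *Assume the Exponential Time Hypothesis. Even for $d=1$ and unit profits, no algorithm with the guarantee of Theorem 2.2 runs in time $F(\epsilon)N^{o(\epsilon^{-1/24})}$, for any computable function $F$.*

In the model of Dean, Goemans and Vondrák [8], $d=1$ and there is no parameter $p$. Items are inserted one by one until the knapsack overflows, and each item that fits earns its profit. A non-adaptive policy is an ordering $\pi$, and its value is
$$\sum_kv_{\pi(k)}\Pr[X_{\pi(1)}+\dots+X_{\pi(k)}\le C].$$
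They find an ordering within a factor 4 of the optimum, even against adaptive policies. The approximation schemes we know for this model [2, 20] enlarge the knapsack.

**Theorem 4.3.** *There is a PTAS for finding the best ordering, for arbitrary size distributions and with the original capacity.*

## 5 An Application to Routing

Consider a directed graph with a source and a sink, whose $n$ edges have independent nonnegative travel times. We want the path most likely to arrive by a deadline. Nikolova, Kelner, Brand and Mitzenmacher [22] studied Gaussian travel times. For general distributions, the schemes of [19, 20] extend the deadline by a factor $1+\epsilon$, or assume a utility with a continuity condition.

**Theorem 5.1.** *In time $N^{\mathrm{poly}(1/\epsilon)}$ we can compute a list of source–sink paths with the following property. For every source–sink path $\pi$, the list contains a path $\pi'$ such that*
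$$\Pr[X_{\pi'}\le t]\ge\Pr[X_\pi\le t]-\epsilon\qquad\text{for all }t.$$

**Proof.** Apply Theorem 2.1 to the edges, with $d=1$. Guess the template for $\pi$ and the set $G$ of heavy edges of $\pi$. Round the signatures of light edges down to multiples of $\tau/n$.

Consider walks from the source with at most $n$ edges, which use no heavy edge outside $G$ and use each edge of $G$ at most once. The *state* of a walk consists of its endpoint, its number of edges, the subset of $G$ it has used, and the rounded signature sum of its light edges. There are $2^{|G|}n^{O(D)}$ states. Dynamic programming finds a walk of least total center for each state. For each walk found that ends at the sink, we delete its cycles and list the resulting path.

Let $\omega$ be the walk found for the state of $\pi$. The light edges of $\omega$ and of $\pi$ have signature sums within $\tau$ of each other, and $a(\omega)\le a(\pi)$. Give repeated edges of $\omega$ independent copies of their travel times. Property 2 yields
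$$\Pr[X_\omega\le t]\ge\Pr[X_\omega-a(\omega)\le t-a(\pi)]\ge\Pr[X_\pi\le t]-\epsilon .$$
The path obtained from $\omega$ keeps at most one copy of each edge, so its travel time is stochastically no larger than $X_\omega$. ∎

With Lemma 2.3, this gives an additive approximation scheme for the exact deadline. The same list serves every nonincreasing utility with values in $[0,1]$, since such a utility is an average of threshold functions.

## 6 Open Problems

Is there a PTAS for the best *adaptive* policy that does not enlarge the knapsack? The best polynomial-time factor we know is $2+\epsilon$ [21], and our results do not improve it. Our method controls a bounded number of subset sums, whereas an adaptive policy can react to the exact remaining capacity after every item.

Theorems 2.2 and 4.2 show that the exponent is polynomial in $1/\epsilon$, but they leave its degree open. We have not tried to optimize either bound.

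Finally, we would like to extend Theorem 5.1 to spanning trees and perfect matchings. It would be enough to minimize one binary-encoded weight, the center, subject to a fixed number of exact constraints with small coefficients.

## Appendix: Skipped Proofs

**Proof of Theorem 4.1(a).** Sizes are nonnegative and independent. So $f$ is monotone, and for disjoint sets $A$ and $B$,
$$1-f(A\cup B)\le(1-f(A))(1-f(B)).\tag{7}$$

Let $\gamma=p(1-p)/2$. The algorithm returns the best of the following candidates:

- all feasible sets of at most $\lceil1/\epsilon\rceil$ items, whose overflow probabilities can be computed exactly;
- the output of Theorem 2.2 with overflow probability $p-\gamma$ and accuracy $\min\{\epsilon,\gamma\}$.

All candidates are feasible. Let $S$ be optimal, let $G$ be its $\lceil1/\epsilon\rceil$ most profitable items (all of $S$ if it has fewer), and let $R=S\setminus G$. If $f(R)\le p-\gamma$, we are done, because $G$ or $R$ carries half the profit.

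Otherwise, order $R$ arbitrarily. Let $A$ be its longest prefix with $f(A)\le p-\gamma$, let $b$ be the next item, and let $B=S\setminus(A\cup\{b\})$. By (7),
$$1-p\le(1-p+\gamma)(1-f(B)),$$
so $f(B)\le\gamma/(1-p)=p/2\le p-\gamma$. Since $v_b\le\epsilon\,\mathrm{OPT}$, one of $A$ and $B$ has profit at least $(1-\epsilon)\mathrm{OPT}/2$. The algorithm thus obtains at least $(1-\epsilon)^2\mathrm{OPT}/2\ge(\frac12-\epsilon)\mathrm{OPT}$. ∎

Parts (b) and (c) use the following reduction.

**Lemma A.1.** *Fix $k\ge2$. Given a $k$-uniform hypergraph with $m\geq 1$ edges, we can construct in polynomial time one item per vertex, a capacity, and a number $p_0\le2^{-m}$, such that $f(S)\le p_0$ if and only if $S$ is independent.*

**Proof.** An *incidence* is a pair $(e,j)\in[m]\times[k]$, and it belongs to the $j$-th vertex of edge $e$. Let $B=km+1$, $M=B^{2k+1}$ and $E=B+\dots+B^{k-1}$. Define
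$$w_{e,j}=M+B^{k+j}+eB^j\quad(j<k),\qquad w_{e,k}=M+B^{2k}+(m-e)E,$$
$$W=kM+\sum_{j=1}^kB^{k+j}+mE .$$

We claim that a set of incidences has total $W$ if and only if it consists of the $k$ incidences of one edge. Fewer than $k$ incidences give less than $kM$, and more than $k$ give at least $(k+1)M>W$. For exactly $k$ incidences, the base-$B$ digits below $M$ add without carries. The digits $k+1,\dots,2k$ then force one incidence $(e_j,j)$ for each $j$. Digit $j<k$ forces $e_j=e_k$. The converse is immediate.

Let $\rho=2^{-km-2}$. For each incidence $(e,j)$ of a vertex, its item takes the size $w_{e,j}$ with probability $\rho^{w_{e,j}}$. Otherwise its size is zero. Set $C=W-1$ and $p_0=\rho^W/2$. Since $W=\mathrm{poly}(m)$, all numbers have polynomial length.

If $S$ contains an edge, the $k$ incidences of that edge occur together with probability $\rho^W$, so $f(S)>p_0$. If $S$ is independent, an overflow requires a set of incidences, of distinct vertices, with total at least $W+1$. Each such set occurs with probability at most $\rho^{W+1}$, and there are at most $2^{km}$ sets. Hence $f(S)\le\rho^W/4<p_0$. ∎

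**Proof of Theorem 4.1(b) and (c).** For (c), take $k=2$ and unit profits. It is NP-hard to approximate either the independence number or the chromatic number of an $n$-vertex graph within $n^{1-\epsilon}$ [23].

For (b), we use the theorem of Dinur, Guruswami, Khot and Regev [10]. Fix $k\ge3$ and $\gamma>0$, and consider $k$-uniform hypergraphs whose vertex weights sum to 1. It is NP-hard to distinguish those with an independent set of weight at least $1-\frac1{k-1}-\gamma$ from those whose independent sets all have weight at most $\gamma$.

Apply Lemma A.1 with the weights as profits. We may assume $p_0<p$. Add one item of profit 1, whose size is 0 with probability $(1-p)/(1-p_0)$ and $C+1$ otherwise.

A set containing this item is feasible exactly when its other items are independent. A set without it has profit at most 1. So the optimum is at least $2-\frac1{k-1}-\gamma$ in the first case, and at most $1+\gamma$ in the second. Take $k$ large and $\gamma$ small. ∎

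**Proof of Theorem 4.2.** Consider a graph on the vertex set $[n']$, properly colored with $k\geq 3$ colors. Under the Exponential Time Hypothesis, deciding whether it has a $k$-clique cannot be done in time $F(k)(n')^{o(k)}$ for any computable $F$ [3, Chapter 14].

Let $g=\binom k2$, and label the pairs of colors $n'+1,\dots,n'+g$. Put
$$M=2(n'+g)+1,\qquad C=2M,\qquad q=1/(1000g^6).$$
Each edge becomes an item of profit 1 with three *slots*:

- For each endpoint $x$, the item takes each of the sizes $M+2x$ and $M-2x$ with probability $q$.
- For the label $x$ of its color pair, it takes each of the sizes $M+2x+1$ and $M-2x$ with probability $gq$.

Otherwise its size is zero. No item overflows on its own.

Take one slot from each of two items, and consider the four combinations of their sizes. If the labels differ, exactly two combinations overflow. If the labels are the same vertex, exactly one does. If they are the same color pair, exactly three do. Hence distinct edges $e$ and $e'$ overflow together with probability
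$$q^2\big(2(g+2)^2-|e\cap e'|+g^2\cdot\mathbf 1[e,e'\text{ have the same color pair}]\big).$$

Let $|S|=g$, and let $q^2\Lambda(S)$ be the sum of these probabilities over the pairs in $S$. The expected number of nonzero sizes is $\sigma=g(2g+4)q\le6g^2q$.

Three or more sizes are nonzero with probability at most $\sigma^3$. Requiring all other sizes to be zero multiplies each pair's probability by at least $1-\sigma$, and $q^2\Lambda(S)\le\sigma^2$. Therefore
$$|f(S)-q^2\Lambda(S)|\le\sigma^3\le q^2/4 .$$

Put $\Lambda_0=2(g+2)^2\binom g2-k\binom{k-1}2$. If $S$ repeats a color pair, then $\Lambda(S)>\Lambda_0$, because $g^2>\binom g2$. Otherwise each color meets exactly $k-1$ edges of $S$. So at most $k\binom{k-1}2$ pairs of edges share a vertex, with equality exactly when $S$ is the edge set of a clique.

Thus the integer $\Lambda(S)$ equals $\Lambda_0$ for a clique, and is at least $\Lambda_0+1$ otherwise. Set
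$$p=q^2(\Lambda_0+\tfrac14),\qquad\epsilon=q^2/4=\Theta(k^{-24}).$$
If there is a clique, then $\mathrm{OPT}\ge g$, and since $\epsilon<1/g$ the algorithm returns at least $g$ items. If there is none, every set of at least $g$ items has overflow probability at least $p+2\epsilon$. The algorithm therefore decides whether a clique exists. ∎

**Proof of Theorem 4.3.** Assume that $1/\epsilon$ is an integer, and let $R=1/\epsilon^2$. Number the items in an optimal order, whose value we call $V$. Let $F_k=\Pr[X_1+\dots+X_k\le C]$, and let $m$ be the first index with $F_m<\epsilon$. If there is none, take $m=n+1$. If $m=n+1$, or if item $m$ can never fit, omit the mandatory item and the term of item $m$ below.

For $k>m$ we have $F_k\le F_m\Pr[X_{m+1}+\dots+X_k\le C]$. Since the ordering that starts with $m+1,\dots,n$ has value at most $V$, these items contribute at most $\epsilon V$.

Guess the identity of item $m$. Let $q=\Pr[X_m\le C]$, and let $\tilde X$ be $X_m$ conditioned on fitting. Placing item $m$ first shows that $v_mq\le V$.

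We apply Lemma 2.4 with accuracy $\epsilon^2$, in coordinates $0,\dots,R$, each of capacity $C$. The instance is as follows.

- The mandatory item has profit zero, and size $\tilde X$ in coordinate 0 and zero elsewhere.
- Each original item $i\ne m$ gives a group of items $(i,\ell)$, for $1/\epsilon\le\ell\le R$. Item $(i,\ell)$ has profit $v_i\ell/R$, and size $X_i$ in each of the coordinates $0,\dots,\ell$ and zero elsewhere.

Consider the selection that takes $(k,\lfloor RF_k\rfloor)$ for every $k<m$. Since $RF_k\ge1/\epsilon$, its profit is at least $(1-\epsilon)\sum_{k<m}v_kF_k$. Its load in a coordinate $\ell\ge1$ is the size of a prefix that fits with probability at least $\ell/R$. Its load in coordinate 0 fits with probability $F_m/q$.

Take the listed selection that Lemma 2.4 provides for it. Insert its original items in decreasing order of $\ell$, then item $m$, and then the rest.

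An item selected at level $\ell$ fits with probability at least $\ell/R-\epsilon^2\ge(1-\epsilon)\ell/R$. Item $m$ fits with probability at least $F_m-q\epsilon^2$. So this ordering has value at least
$$(1-\epsilon)^2(1-\epsilon^2)\sum_{k<m}v_kF_k+v_mF_m-\epsilon^2V\ \ge\ (1-O(\epsilon))V .$$

It remains to choose among the listed orderings. The contribution of item $i$ to an ordering is $v_i\Pr[X_i\le C]$, which is at most $V$, times a probability conditioned on $X_i\le C$. Lemma 2.3 estimates that probability to within $\epsilon/n$. So we can evaluate every ordering to within $\epsilon V$ and return the best. The dimension depends only on $\epsilon$, so the running time is polynomial for fixed $\epsilon$. ∎
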